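\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=500pt,textheight=650pt,centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\title{Branched polymers are not mean-field\\ below eight dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lattice trees and branched polymers are predicted to have upper critical
dimension eight. Much is known in higher dimensions. In lower dimensions, outside
the cases $d=2,3$ of the continuum model solved by Brydges and Imbrie, the
counting exponent $\theta$ was not known to differ from its mean-field value
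$\frac52$. For the Brydges--Imbrie model we prove that $\theta\le 3-\frac4d$, with no
small parameter, so that $\theta<\frac52$ for every $d<8$. We also prove that
$\theta=\frac52$ for all $d>8$ if the repulsion is weak, and for hard spheres if $d$ is
large. It follows that the singularity which determines the radius of convergence
of the Mayer series of the hard-sphere gas is non-classical in all dimensions below six.
For lattice trees and lattice animals we prove that $\theta\le3-\frac2d$, which excludes
the mean-field value in dimensions two and three. The continuum proofs rest on the
divergence theorem, which also gives bounds on all spatial moments in every dimension.
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

The number of lattice trees of size $n$ in $\Z^d$, counted modulo translation, is
expected to behave like $\lambda^nn^{-\theta}$. The exponent $\theta$ should be the same
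for lattice animals and for branched polymers in $\R^d$. Lubensky and Isaacson
\cite{LI79} predicted that the upper critical dimension is eight, so that $\theta$ takes
its mean-field value $\frac52$ for $d>8$ and is smaller for $d<8$.

The first half of this prediction is well understood. Hara and Slade \cite{HS90,HS92}
proved it for spread-out lattice trees, and later work identified the scaling limit
\cite{DS98,Holm08}. Sakai and Slade \cite{SS19} proved diffusive bounds on all spatial
moments in the same setting. A recent alternative to the lace expansion is developed in
\cite{DMPS26}.

Much less is known about the second half. The general bounds for lattice trees are
$\theta\ge1-\frac1d$ \cite{Madr95} and the mean-field bound $\theta\le\frac52$
\cite{BFG86,TH87}. For a continuum model, Brydges and Imbrie \cite{BI03a} proved the
dimensional reduction predicted by Parisi and Sourlas \cite{PS81}. This gives $\theta=1$
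for $d=2$ and $\theta=\frac32$ for $d=3$ (see also \cite{KW09}), but for $d\ge4$ it leads
to an unsolved gas. For percolation models, hyperscaling inequalities \cite{CC87,Saka02}
show that certain sets of exponents cannot all be mean-field in low dimensions, without
saying which member of the set fails. As far as we know, the inequality $\theta<\frac52$
has been open for lattice trees in every dimension $d\ge2$, and for the continuum model
when $4\le d\le7$.

In this paper, we prove both halves of the prediction for the model of Brydges and Imbrie.
The main result is the bound $\theta\le3-\frac4d$. It holds for every strength of the
repulsion, including hard spheres. It is exact at $d=2$, and it reaches $\frac52$ precisely
at $d=8$. For lattice trees and lattice animals we obtain the weaker bound
$\theta\le3-\frac2d$, which settles the question for $d=2,3$. The lattice problem for
$4\le d\le7$ remains open. We do not prove that the exponents exist in low dimensions.
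Our theorems are unconditional inequalities for partial sums and generating functions,
and they are translated into statements about exponents in Section~\ref{sec:exp}.

Our method is elementary. We write the displacement between two monomers as the sum of the
bond vectors between them, and cut the polymer at each of these bonds. The two pieces
touch, so their relative position lies on the boundary of the set of positions at which they
overlap. The divergence theorem turns the resulting flux into an integral over that set,
whose volume is at most a constant times the product of the sizes of the pieces. This gives
a closed recursive inequality for the number of polymers. The underlying identity,
Lemma~\ref{lem:div}, is in substance the relation between two-point functions found by
Brydges and Imbrie \cite{BI03b} using supersymmetry, written entirely in terms of polymers.
We prove it directly. Our contribution lies in the estimates drawn from it.

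\subsection{Branched polymers}

Let $d\ge2$ and $\beta\in(0,1]$. Let $\sigma$ be the uniform probability measure on the unit
sphere in $\R^d$, let $B_r$ be the closed ball of radius $r$ about the origin, and let $v_d$
be the volume of $B_1$.

A \emph{polymer} $T$ of size $|T|=n$ consists of a tree on $\{1,\dots,n\}$ and positions
$x_1=0,x_2,\dots,x_n\in\R^d$, with $|x_i-x_j|=1$ for each bond $\{i,j\}$ of the tree. The
vertices are called \emph{monomers}, and monomer $1$ is the \emph{root}. We write $a\in T$ both
for a monomer and for its position. Let $I(T)$ be the number of unordered pairs of distinct
monomers at distance strictly less than $1$. We define a measure on polymers of size $n$ by
\begin{equation}\label{e:nu}
 \nu_n(\dd T)=\frac1{(n-1)!}\sum_{\text{trees}}(1-\beta)^{I(T)}
 \prod_{\text{bonds }\{i,j\}}\sigma\big(\dd(x_j-x_i)\big),
\end{equation}
with $0^0=1$. For $\beta=1$ the monomers are hard spheres of unit diameter, and bonded
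spheres touch. Up to the normalisation of $\sigma$, this is the model of \cite{BI03a,KW09}.
For $\beta<1$ overlaps are penalised but allowed.

Let $a_n$ be the total mass of $\nu_n$. The \emph{one-point function} and the
\emph{susceptibility} are
\begin{equation}\label{e:gchi}
 g(z)=\sum_{n=1}^\infty a_nz^n,\qquad \chi(z)=\sum_{n=1}^\infty na_nz^n .
\end{equation}
Their common radius of convergence is denoted $z_c$. Cayley's formula gives $a_n\le e^n$.
A path starting at the root whose steps all have first coordinate larger than $\frac12$ has
$I=0$, so $a_n\ge c^n$ for some $c>0$. Hence $0<z_c<\infty$. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\beta\in(0,1]$. For every $N\ge1$,
\begin{equation}\label{e:main}
 \sum_{n=1}^N n^{1-2/d}a_nz_c^n\ge\frac{(\beta N)^{2/d}}{8e}.
\end{equation}
Consequently,
\begin{equation}\label{e:main2}
 \limsup_{n\to\infty}n^{2-4/d}a_nz_c^n>0,\qquad
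 \limsup_{z\uparrow z_c}\,(z_c-z)^{4/d}\chi(z)>0,
\end{equation}
and $g(z_c)=\infty$ if $d\le4$.
\end{theorem}

Mean-field behaviour means that $\chi(z)$ is of order $(z_c-z)^{-1/2}$. By \eqref{e:main2},
this fails by a power in each dimension $d\le7$.

The \emph{two-point function} is the rotation invariant measure on $\R^d$ given by
\begin{equation}
 G_z=\sum_{n=1}^\infty z^nG^{(n)},\qquad G^{(n)}=\int\nu_n(\dd T)\sum_{a\in T}\delta_a .
\end{equation}
Its total mass is $\chi(z)$. The next theorem is a counterpart of the moment bounds of
\cite{SS19}, with the susceptibility in the role of the length of the backbone. It requires
neither high dimension nor a small parameter.

\begin{theorem}\label{thm:mom}
Let $d\ge2$ and $\beta\in(0,1]$. For each $s\ge0$ there is a constant $c_s=c_s(d)$ such that,
for $0<z<z_c$,
\begin{equation}\label{e:mom}
 \int|x|^2G_z(\dd x)\le\chi(z)^2,\qquad
 \int|x|^sG_z(\dd x)\le c_s\,\chi(z)\big(1+\chi(z)\big)^{s/2}.
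\end{equation}
Moreover, $G_{z_c}(B_r)\ge\frac14r^2$ for all $r>0$, and the critical square diagram
$G_{z_c}^{*4}(B_2)$ is infinite if $d\le8$.
\end{theorem}

The number eight in these theorems cannot be increased. We write $f\asymp h$ when $f/h$ is
bounded above and below by positive constants.

\begin{theorem}\label{thm:mf}
There is an absolute constant $\varepsilon_0>0$ such that the following holds whenever $d>8$ and
$\beta\le\min\{1,\varepsilon_0d\}$. The critical square diagram is finite,
$G_{z_c}(B_r)\asymp r^2$ for $r\ge1$, and, as $z\uparrow z_c$,
\begin{equation}
 \chi(z)\asymp(z_c-z)^{-1/2},\qquad
 \frac1{\chi(z)}\int|x|^2G_z(\dd x)\asymp(z_c-z)^{-1/2}.
\end{equation}
\end{theorem}

Theorem~\ref{thm:mf} covers weak repulsion for all $d>8$, and hard spheres for all sufficiently
large $d$. These correspond to the spread-out and nearest-neighbour cases of \cite{HS90}.

\subsection{The hard-sphere gas}

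Let $\rho(z)=\sum_{n\ge1}\rho_nz^n$ be the Mayer series for the density of the gas of hard spheres
of unit diameter in $\R^m$, at activity $z$. Its coefficients alternate in sign, so it is singular
at $z=-z_0$, where $z_0$ is its radius of convergence. This \emph{repulsive-core singularity} is
believed to lie in the universality class of the Yang--Lee edge \cite{LF95}. The classical
behaviour is $\rho'(z)\asymp(z+z_0)^{-1/2}$.

In our normalisation, the dimensional reduction theorem of \cite{BI03a} states that
\begin{equation}\label{e:BI}
 \rho_n=(-v_m)^{n-1}a_n\qquad(n\ge1),
\end{equation}
where $a_n$ is computed with $\beta=1$ and $d=m+2$. Thus $\rho'(z)=g'(-v_mz)$, and
Theorems~\ref{thm:main} and \ref{thm:mf} give the following corollary. We make no other use of
\eqref{e:BI}.

\begin{cor}\label{cor:gas}
For the hard-sphere gas in $\R^m$, $m\ge1$,
\begin{equation}
 \limsup_{z\downarrow-z_0}\,(z+z_0)^{4/(m+2)}\rho'(z)>0 .
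\end{equation}
In particular, the singularity is non-classical for $m\le5$. For hard discs in the plane,
$\rho(z)\to-\infty$ as $z\downarrow-z_0$. For all sufficiently large $m$,
$\rho'(z)\asymp(z+z_0)^{-1/2}$ as $z\downarrow-z_0$.
\end{cor}

\subsection{Lattice trees and lattice animals}\label{sec:latdef}

Let $D:\Z^d\to[0,\infty)$ be even and finitely supported, with $D(0)=0$ and $D\not\equiv0$.
A \emph{bond} is a pair $\{x,y\}$ with $D(x-y)>0$. A \emph{bond animal} is a finite connected set of
bonds, and it is a \emph{lattice tree} if it has no cycle. In both cases the size is the number of
bonds, and the weight is the product of $D(x-y)$ over the bonds. A \emph{site animal} is a finite set
of sites which is connected by bonds. Its size is its number of sites, and its weight is $1$.
Nearest-neighbour site animals are the polyominoes ($d=2$) and polycubes ($d=3$).

For any one of these three models, let $t_n$ be the total weight of the objects of size $n$, modulo
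translation. We set $a_n=nt_n$ and define $g$, $\chi$ and $z_c$ as in \eqref{e:gchi}. Since the
underlying graph has bounded degree and contains arbitrarily long paths, $0<z_c<\infty$.

\begin{theorem}\label{thm:lat}
Let $d\ge2$. For lattice trees, bond animals and site animals, there is a $c>0$ such that
\begin{equation}
 \sum_{n=1}^Nn^{2-1/d}t_nz_c^n\ge cN^{1/d}\qquad(N\ge1).
\end{equation}
Consequently,
\begin{equation}
 \limsup_{n\to\infty}n^{3-2/d}t_nz_c^n>0,\qquad
 \limsup_{z\uparrow z_c}\,(z_c-z)^{2/d}\chi(z)>0,
\end{equation}
and $g(z_c)=\infty$ if $d=2$.
\end{theorem}

\subsection{Critical exponents}\label{sec:exp}

The exponents $\theta$, $\gamma$ and $\nu$ are defined, when they exist, by
\begin{equation}
 a_nz_c^n=n^{1-\theta+o(1)},\qquad \chi(z)=(z_c-z)^{-\gamma+o(1)},\qquad
 \frac1{\chi(z)}\int|x|^2G_z(\dd x)=(z_c-z)^{-2\nu+o(1)}.
\end{equation}
If $\theta$ exists then $\gamma=3-\theta$. For branched polymers, Theorems~\ref{thm:main} and
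\ref{thm:mom} give
\begin{equation}
 \theta\le3-\frac4d,\qquad\gamma\ge\frac4d,\qquad\nu\le\frac\gamma2 ,
\end{equation}
while Theorem~\ref{thm:mf} gives $\gamma=\frac12$ and $\nu=\frac14$. The statement $\theta=\frac52$ for
$d>8$ is to be read in this sense. For the lattice models, Theorem~\ref{thm:lat} gives $\theta\le2$
for $d=2$ and $\theta\le\frac73$ for $d=3$.

The following table compares the continuum bound with the predicted values of $\theta$. Those for
$d=5,6,7$ are numerical estimates from \cite{HNG05}.
\begin{center}
\begin{tabular}{l|ccccccc}
$d$ & 2 & 3 & 4 & 5 & 6 & 7 & 8\\ \hline
$3-4/d$ & 1 & 1.67 & 2 & 2.20 & 2.33 & 2.43 & 2.5\\
predicted $\theta$ & 1 & 1.5 & 1.83 & 2.08 & 2.26 & 2.40 & 2.5
\end{tabular}
\end{center}

\section{Sufficient condition on the coefficients}

Theorems~\ref{thm:main} and \ref{thm:lat} both follow from a convolution inequality. Sums over
$k+l=n$ are always taken over positive integers $k$ and $l$.

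\begin{lemma}\label{lem:suff}
Let $0<\alpha\le1$ and $A>0$. Let $a_n\ge0$, and suppose that the series \eqref{e:gchi} have radius of
convergence $z_c\in(0,\infty)$. If
\begin{equation}\label{e:rec}
 (n-1)a_n\le A\sum_{k+l=n}(kl)^{1-\alpha}a_ka_l\qquad(n\ge2),
\end{equation}
then
\begin{equation}\label{e:sum}
 \sum_{n=1}^Nn^{1-\alpha}a_nz_c^n\ge\frac{N^\alpha}{8eA}\qquad(N\ge1).
\end{equation}
Also, $\limsup_{n\to\infty}n^{2-2\alpha}a_nz_c^n>0$ and
$\limsup_{z\uparrow z_c}(z_c-z)^{2\alpha}\chi(z)>0$, and $g(z_c)=\infty$ if $\alpha\ge\frac12$.
\end{lemma}

\begin{proof}
Let $b_n=n^{1-\alpha}a_nz_c^n$. Fix $N$, let $b=\sum_{n\le N}b_n$, and suppose that
$8eAb\le N^\alpha$. Since $n-1\ge n/2$ for $n\ge2$, \eqref{e:rec} gives
\begin{equation}
 b_n\le2AN^{-\alpha}\sum_{k+l=n}b_kb_l\qquad(n>N).
\end{equation}
The sums $F_M=\sum_{n\le M}b_ne^{n/N}$ therefore satisfy $F_N\le eb$ and
\begin{equation}
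 F_M\le eb+2AN^{-\alpha}F_{M-1}^2\qquad(M>N).
\end{equation}
By induction, $F_M\le2eb$ for all $M$. Then $g(z_ce^{1/N})<\infty$, contrary to the definition of
$z_c$. This proves \eqref{e:sum}.

Let $S_N=\sum_{n\le N}na_nz_c^n$. The left-hand side of \eqref{e:sum} is at most
$\sum_{j\ge0:\,2^j\le N}2^{-j\alpha}S_{2^{j+1}}$, so \eqref{e:sum} is incompatible with
$S_N=o(N^{2\alpha})$. But $S_N=o(N^{2\alpha})$ would follow from the failure of any of the three remaining
assertions. For the first, we sum over $n$. For the second, we use $S_N\le e\chi(z_ce^{-1/N})$. For the
third, $g(z_c)<\infty$ gives $S_N=o(N)$ by dominated convergence.
\end{proof}

\begin{prop}\label{prop:rec}
Let $d\ge2$.

{\rm(i)} For branched polymers, \eqref{e:rec} holds with $\alpha=2/d$ and $A=\beta^{-2/d}$.

{\rm(ii)} For the three lattice models, \eqref{e:rec} holds with $\alpha=1/d$ and some finite $A$.
\end{prop}

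Theorems~\ref{thm:main} and \ref{thm:lat} are immediate from Lemma~\ref{lem:suff} and
Proposition~\ref{prop:rec}. Part~(i) of the proposition is proved in Section~\ref{sec:bp}, and
part~(ii) in Section~\ref{sec:lat}. For later use, we note that \eqref{e:sum} implies
$\chi(z)\uparrow\infty$ as $z\uparrow z_c$, in every dimension.

\section{Branched polymers: proof of Theorems~\ref{thm:main}--\ref{thm:mf}}\label{sec:bp}

\subsection{The divergence identity}

Let $\phi$ be the indicator function of the open unit ball, and let $U=\phi/v_d$. Given polymers $S$ and
$T$, and $y\in\R^d$, let
\begin{equation}
 M(y)=\sum_{a\in S}\sum_{b\in T}\phi(y+b-a),\qquad W(y)=(1-\beta)^{M(y)}.
\end{equation}
Thus $M(y)$ counts the overlaps between $S$ and $T+y$, and $W(y)$ is their weight. We define
\begin{equation}\label{e:V}
 V^{(n)}(y)=\frac1{\beta v_d}\sum_{k+l=n}\iint\big(1-W(y)\big)\,\nu_k(\dd S)\,\nu_l(\dd T),
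 \qquad V_z=\sum_{n=1}^\infty z^nV^{(n)} .
\end{equation}
Since $0\le1-W\le\beta M$, and since the measures $G^{(k)}$ are symmetric,
\begin{equation}\label{e:Vup}
 0\le V^{(n)}\le\sum_{k+l=n}G^{(k)}*U*G^{(l)} .
\end{equation}
Both $G^{(n)}$ and $V^{(n)}$ have compact support.

\begin{lemma}\label{lem:div}
For every $n\ge1$ and every continuously differentiable $f:\R^d\to\R^d$,
\begin{equation}\label{e:div}
 \int x\cdot f(x)\,G^{(n)}(\dd x)=\frac1d\int V^{(n)}(y)\,\dv f(y)\,\dd y .
\end{equation}
\end{lemma}

\begin{proof}
Both sides vanish for $n=1$, so let $n\ge2$. The left-hand side is the integral of
$\sum_{i=2}^nx_i\cdot f(x_i)$ with respect to $\nu_n$. We replace the first factor $x_i$ by the sum of the
bond vectors $u$ along the path from the root to monomer $i$, each directed away from the root.

Deleting one of these bonds leaves two pieces. Let $S$ be the piece containing the root. Let $T$ be the
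other piece, rooted at monomer $i$ and translated by $-x_i$. The deleted bond joins some $a\in S$ to
$x_i+b$ for some $b\in T$, so that $x_i=a-b+u$. The factor $(1-\beta)^I$ of the original polymer is the
product of those of $S$ and $T$ and of $W(x_i)$. The bond vectors in \eqref{e:nu} are integrated
independently against the symmetric measure $\sigma$, so the change of root does not affect that
integral. If $|S|=k$ and $|T|=l$, then the choice of $i$ and of the labels in $S$ produces the factor
\begin{equation}
 \frac{n-1}{(n-1)!}\binom{n-2}{k-1}=\frac1{(k-1)!\,(l-1)!}.
\end{equation}
The left-hand side of \eqref{e:div} is therefore equal to
\begin{equation}\label{e:cut}
 \sum_{k+l=n}\iint\nu_k(\dd S)\,\nu_l(\dd T)\sum_{a\in S}\sum_{b\in T}
 \int\sigma(\dd u)\;u\cdot f(a-b+u)\,W(a-b+u).
\end{equation}

For almost every $(S,T)$, the $kl$ points $a-b$ are distinct. Indeed, the difference of two of them is a
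signed sum of a non-empty set of bond vectors, and $\sigma$ has no atoms. Fix such a pair $(S,T)$. Retain
each of the open unit balls centred at the points $a-b$ independently with probability $\beta$, and let
$\Omega$ be the union of the retained balls. Then $y\in\Omega$ with probability $1-W(y)$. Two distinct unit
spheres meet in a set of zero area, and each has area $dv_d$. By the divergence theorem,
\begin{equation}
 \int_\Omega\dv f=dv_d\sum_{(a,b)\text{ retained}}\int\sigma(\dd u)\;u\cdot f(a-b+u)\,
 \mathbf 1_{\{a-b+u\notin\Omega\}} .
\end{equation}
The indicator does not depend on whether $(a,b)$ itself is retained. Taking expectations, we obtain
\begin{equation}
 \int(1-W)\dv f=\beta dv_d\sum_{a\in S}\sum_{b\in T}\int\sigma(\dd u)\;u\cdot f(a-b+u)\,W(a-b+u).
\end{equation}
Substitution into \eqref{e:cut} gives \eqref{e:div}.
\end{proof}

\subsection{The recursion and the spatial moments}

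\begin{proof}[Proof of Proposition~\ref{prop:rec}(i)]
We apply Lemma~\ref{lem:div} with $f(x)=x/(|x|^2+\varepsilon)$, where $\varepsilon>0$. Its divergence
\begin{equation}
 \dv f(y)=\frac{d-2}{|y|^2+\varepsilon}+\frac{2\varepsilon}{(|y|^2+\varepsilon)^2}
\end{equation}
is a positive decreasing function of $|y|$. If $|S|=k$ and $|T|=l$, then
\begin{equation}
 0\le1-W\le1,\qquad\int(1-W)\le\beta\int M=\beta kl\,v_d .
\end{equation}
Among functions obeying these two constraints, the integral against $\dv f$ is largest for the indicator
of the ball $B_R$ with $R^d=\beta kl$. Hence
\begin{equation}
 \int(1-W)\dv f\le\int_{B_R}\dv f=\frac{dv_dR^d}{R^2+\varepsilon}\le dv_d(\beta kl)^{1-2/d}.
\end{equation}
With \eqref{e:V} and \eqref{e:div}, this gives
\begin{equation}
 \int\frac{|x|^2}{|x|^2+\varepsilon}\,G^{(n)}(\dd x)\le\beta^{-2/d}\sum_{k+l=n}(kl)^{1-2/d}a_ka_l .
\end{equation}
Almost surely the root is the only monomer at the origin, so the left-hand side tends to $(n-1)a_n$ as
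$\varepsilon\downarrow0$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. From now on we often omit $z$ from the notation.

\begin{proof}[Proof of Theorem~\ref{thm:mom}]
With $f(x)=x$, Lemma~\ref{lem:div} and \eqref{e:Vup} give
\begin{equation}\label{e:second}
 \int|x|^2G(\dd x)=\int V\le\chi^2 .
\end{equation}
For the other moments, let $X_N(t)=\sum_{n\le N}z^n\int e^{tx^1}G^{(n)}(\dd x)$, where $x^1$ is the first
coordinate of $x$. We take $f(x)=(e^{tx^1},0,\dots,0)$. Since $\int e^{tx^1}U(x)\,\dd x\le\cosh t\le d$ for
$0\le t\le1$, we find that
\begin{equation}
 X_N'(t)\le tX_N(t)^2\qquad(0\le t\le1).
\end{equation}
Thus $1/X_N(t)\ge1/\chi-t^2/2$. We choose $t=(1+\chi)^{-1/2}$ and let $N\to\infty$, to obtain
$\int e^{tx^1}G(\dd x)\le2\chi$. By rotation invariance, this implies the second bound in \eqref{e:mom}.

Given $r>0$, we can choose $z<z_c$ with $\chi(z)=r^2/2$. By \eqref{e:second}, the mass of $G_z$ outside $B_r$
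is at most $\chi^2/r^2=\chi/2$. Therefore $G_{z_c}(B_r)\ge G_z(B_r)\ge r^2/4$.

Finally, let $h=G_{z_c}*U*G_{z_c}$. If $G_{z_c}^{*4}(B_2)$ is finite, then so is
$\int h^2=\int U*U\,\dd G_{z_c}^{*4}$, and the Cauchy--Schwarz inequality gives $\int_{B_{3r}}h=o(r^{d/2})$ as
$r\to\infty$. On the other hand, $\int_{B_{3r}}h\ge G_{z_c}(B_r)^2\ge r^4/16$ for $r\ge1$. These two statements
are compatible only if $d>8$.
\end{proof}

\subsection{Mean-field behaviour above eight dimensions}

In this section $d\ge9$ and $0<z<z_c$. The letter $C$ denotes absolute constants, independent in
particular of $d$, $\beta$ and $z$. We use tree-graph bounds and a differential inequality in the manner of
\cite{AN84,BFG86,TH87}, and a continuity argument as in \cite{HS90}. Lemma~\ref{lem:div} takes the place of
the lace expansion. Let
\begin{equation}
 \nu=\sum_{n=1}^\infty z^n\nu_n,\qquad H=\delta_0+\sigma*G,\qquad J=G+H,\qquad\square=J^{*4}(B_3).
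\end{equation}
The first lemma shows that \eqref{e:Vup} is nearly sharp when $\beta\square/d$ is small.

\begin{lemma}\label{lem:diag}
There is a function $\Pi\ge0$ with $\int\Pi\le C\beta\square/d$ such that
\begin{equation}\label{e:Vlow}
 V\ge G*U*G-G*\Pi*G .
\end{equation}
Also,
\begin{equation}\label{e:diff}
 \chi^3-C\frac{\beta\square}d(1+\chi)^3\le\chi'\le\frac{\chi(1+\chi)^2}z .
\end{equation}
\end{lemma}

\begin{proof}
We begin with two preliminary estimates. Given monomers $a,a'$ of a polymer, let $p$ be the last common
monomer of the paths from the root to $a$ and to $a'$. If $a\ne p$ we delete the first bond on the path from
$p$ to $a$, and we do likewise for $a'$. Discarding the interaction between the pieces gives, for $F\ge0$,
\begin{equation}\label{e:tree}
 \int\nu(\dd T)\sum_{a,a'\in T}F(a,a')\le\iiint G(\dd p)\,H(\dd x)\,H(\dd x')\,F(p+x,p+x').
\end{equation}
The term $\delta_0$ in $H(\dd x)$ accounts for the case where $a$ is the monomer $p$, and similarly for $a'$. Since
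$z\chi'=\int|T|^2\nu(\dd T)$, the choice $F=1$ gives the upper bound in \eqref{e:diff}.

The second estimate is
\begin{equation}\label{e:small}
 \sigma*\sigma*\phi\le\frac{33}d\mathbf 1_{B_3},\qquad\sigma*U*\phi\le\frac{33}d\mathbf 1_{B_3}.
\end{equation}
To prove it, let $X$ and $Y$ be independent and uniform on the spheres of radii $1$ and $r\in[\frac12,1]$. Then
$|x+X+Y|^2$ has mean $1+|x|^2+r^2$ and variance at most $8(|x|^2+r^2)/d$. By Chebyshev's inequality, it is less
than $1$ with probability at most $32/d$. Since $U$ gives mass $2^{-d}\le1/d$ to $B_{1/2}$, \eqref{e:small} follows.

For \eqref{e:Vlow}, we use $1-W\ge\beta M-\frac12\beta^2M(M-1)$. Here $M(M-1)$ is a sum over pairs
$(a,b)\ne(a',b')$. We apply \eqref{e:tree} to both $S$ and $T$. The term with four factors $\delta_0$ is
the excluded case $(a,b)=(a',b')$. Thus \eqref{e:Vlow} holds with
\begin{equation}
 \Pi=\frac\beta{2v_d}\big[(H*\phi*H)^2-\phi^2\big].
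\end{equation}
Since $H^{*4}-\delta_0\le4\sigma*G*H^{*3}\le4\sigma*J^{*4}$, it follows from \eqref{e:small} that
\begin{equation}
 \int\Pi=\frac\beta2\int U*\phi\;\dd(H^{*4}-\delta_0)\le\frac{66\beta\square}d .
\end{equation}

For the lower bound in \eqref{e:diff}, we keep only those $(T,a,a')$ for which $p$ has degree three and
differs from the root, $a$ and $a'$. We translate $p$ to the origin. Removal of $p$ leaves three branches
$T_i+u_i$, where $T_i$ is rooted at the neighbour of $p$ and contains one of the three marked monomers. Hence
\begin{equation}\label{e:star}
 \chi'\ge\int(1-\beta Q)\prod_{i=1}^3|T_i|\,\nu(\dd T_i)\,\sigma(\dd u_i),
\end{equation}
where $Q$ counts the overlaps between different branches, and those between $p$ and a non-root monomer of a
branch. The term $1$ contributes $\chi^3$. By \eqref{e:tree},
\begin{align}
 \int\nu(\dd T)\,|T|\sum_{a\in T}\delta_a&\le(1+\chi)\,G*H\le(1+\chi)J^{*2},\\
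 \int\nu(\dd T)\,|T|\sum_{a\ne\text{root}}\delta_a
 &\le(1+\chi)\big[(G-g\delta_0)*H+g\,\sigma*G\big]\le2(1+\chi)\,\sigma*J^{*3}.
\end{align}
In the last step we used $g\delta_0\le G$, and also $G-g\delta_0\le g\,\sigma*G$, which follows by deleting the
first bond of the path from the root. Since $J\ge\delta_0$, the integral of $Q$ in \eqref{e:star} is at most
$9(1+\chi)^3\int\sigma*\sigma*\phi\,\dd J^{*4}$. An application of \eqref{e:small} finishes the proof.
\end{proof}

The bootstrap is carried out for the function
\begin{equation}
 K(z)=\sup_{r\ge1}r^{-2}G_z(B_r).
\end{equation}

\begin{lemma}\label{lem:boot}
There is an absolute constant $C_0\ge1$ such that, if $\kappa\ge1$ and $K(z)\le\kappa$, then
\begin{equation}
 \square\le C_0\kappa^4,\qquad K(z)^2\le C_0\Big(\kappa+\frac\beta d\kappa^6\Big).
\end{equation}
\end{lemma}

\begin{proof}
Summation over dyadic annuli shows that
\begin{equation}\label{e:dyadic}
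 \int(1+|x|/r)^{-3}G(\dd x)\le C\kappa r^2\qquad(r\ge1).
\end{equation}

We first convert this into an infrared bound. Under $\sigma$, the variable $\sqrt d\,u^1$ has density
$c_d(1-y^2/d)_+^{(d-3)/2}$, with $c_d\le C$. For $d\ge9$ this density has an absolutely continuous second
derivative, and its third derivative is bounded in absolute value by
\begin{equation}
 C(1+|y|^3)(1-y^2/d)^{(d-9)/2}\mathbf 1_{\{y^2<d\}}\le C(1+|y|^3)e^{-y^2/2}.
\end{equation}
Three integrations by parts then bound the Fourier transform of $\sigma$ by
$|\hat\sigma(k)|\le C(1+|k|/\sqrt d)^{-3}$. By rotation invariance,
$\hat G(k)=\int\hat\sigma(|x|k)\,G(\dd x)$. We apply \eqref{e:dyadic} with $r=\max\{1,\sqrt d/|k|\}$, and obtain
\begin{equation}\label{e:IR}
 |\hat G(k)|+|\hat J(k)|\le C\kappa\big(1+d/|k|^2\big).
\end{equation}

Let $Z$ be a standard normal vector in $\R^d$. Since
$\E|Z|^{-8}=[(d-2)(d-4)(d-6)(d-8)]^{-1}$, we have $\E(d/|Z|^2)^4\le C$. For a finite measure $\mu$ and
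any $y\in\R^d$,
\begin{equation}
 \mu(y+B_{3r})\le e^{9/2}\int e^{-|x-y|^2/(2r^2)}\mu(\dd x)\le e^{9/2}\,\E|\hat\mu(Z/r)| .
\end{equation}
With \eqref{e:IR}, this gives
\begin{equation}\label{e:balls}
 \square\le C\kappa^4,\qquad\sup_y\,(G*G)(y+B_{3r})\le C\kappa^2r^4\qquad(r\ge1).
\end{equation}

Now fix $r\ge1$, let $w(x)=1+|x|^2/(dr^2)$, and let $f(x)=w(x)^{-d/2}x$. Then
$\dv f=d\,w^{-d/2-1}$, which is positive everywhere and at least $de^{-6}$ on $B_{3r}$. Since $(1+t/d)^{d/2}$ is
increasing in $d$, we also have $0\le x\cdot f(x)\le Cr^2(1+|x|/r)^{-7}$. By Lemma~\ref{lem:div} and
\eqref{e:dyadic},
\begin{equation}\label{e:upper}
 \int_{B_{3r}}V\le e^6\int x\cdot f(x)\,G(\dd x)\le C\kappa r^4 .
\end{equation}
On the other hand, Lemma~\ref{lem:diag} and \eqref{e:balls} give
\begin{equation}\label{e:lower}
 \int_{B_{3r}}V\ge G(B_r)^2-C\frac\beta d\kappa^6r^4 .
\end{equation}
We combine \eqref{e:upper} and \eqref{e:lower}, divide by $r^4$, and take the supremum over $r\ge1$.
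\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mf}]
Let $\kappa=8C_0$, and assume that $\beta/d\le\varepsilon_0\le\kappa^{-5}$. By Lemma~\ref{lem:boot}, $K(z)\le\kappa$ implies
$K(z)\le\kappa/2$. The function $K$ vanishes at $z=0$. It is continuous on $[0,z_c)$, because
$|K(z)-K(z')|\le|\chi(z)-\chi(z')|$. Hence $K(z)\le\kappa/2$ and $\square\le C$ for all $z<z_c$, and by monotone
convergence also for $z=z_c$. With Theorem~\ref{thm:mom}, this proves the statements about $G_{z_c}$.

We now decrease $\varepsilon_0$, if necessary, so that Lemma~\ref{lem:diag} gives $\int\Pi\le\frac12$, and gives
$\frac12\chi^3\le\chi'\le4\chi^3/z$ whenever $\chi\ge1$. Since $\chi(z)\to\infty$ as $z\uparrow z_c$, integration of
$(\chi^{-2})'$ over $(z,z_c)$ yields
\begin{equation}
 z_c-z\le\chi(z)^{-2}\le\frac8z(z_c-z)\qquad\text{whenever }\chi(z)\ge1 .
\end{equation}
Finally, \eqref{e:second} and \eqref{e:Vlow} show that $\frac12\chi^2\le\int|x|^2G(\dd x)\le\chi^2$.
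\end{proof}

\section{Lattice trees and lattice animals: proof of Theorem~\ref{thm:lat}}\label{sec:lat}

On the lattice, two pieces can touch at many places at once, and the sum over contacts is no longer the flux
through a boundary. We therefore give up the cancellation in Lemma~\ref{lem:div}, and use only the fact that a
path from $0$ to $x$ can be cut in at least a constant times $|x|$ places. This replaces the weight $|y|^{-2}$ of
the continuum proof by $|y|^{-1}$. Cutting arguments have been used before to bound the number of lattice
trees; see \cite{JvR92}.

\begin{proof}[Proof of Proposition~\ref{prop:rec}(ii)]
We treat the three models together, and refer to their objects as \emph{clusters}. A \emph{cell} is a site in
the case of site animals, and a bond in the other two cases. The position of a site is the site itself, and
the position of a bond is its lexicographically smaller endpoint. Two sites are adjacent if they form a
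bond, and two bonds are adjacent if they share an endpoint. There is an $L\ge1$ such that the positions of
adjacent cells are within distance $L$.

A cluster is a connected set of cells. Its weight is a product over its cells, and each of its non-empty connected
subsets is again a cluster. The number $a_n=nt_n$ is the total weight of the \emph{rooted} clusters of size $n$,
meaning those with a distinguished cell whose position is $0$. Thus $(n-1)a_n$ is the total weight of the pairs
$(\Gamma,c)$, where $\Gamma$ is a rooted cluster of size $n$ and $c$ is a cell of $\Gamma$ other than the root.

For each $\Gamma$, fix a spanning tree of the adjacency graph of its cells. Let $y$ be the position of $c$. The path
in the spanning tree from the root to $c$ has at least $\max\{1,|y|/L\}\ge(1+|y|)/(2L)$ edges. Deleting one of them
partitions $\Gamma$ into a cluster $S$ containing the root and a cluster containing $c$. We write the latter as $T+y$,
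where $T$ is rooted at the translate of $c$. Different edges give different partitions, so the triple $(S,T,y)$
determines $\Gamma$, $c$ and the deleted edge.

Some cell of $S$ is adjacent to some cell of $T+y$. Hence $y$ belongs to the set $Y(S,T)$ of lattice points within
distance $L$ of a difference $a-b$, with $a$ the position of a cell of $S$ and $b$ that of a cell of $T$. Writing
$w$ for the weight of a cluster, we conclude that
\begin{equation}\label{e:latrec}
 (n-1)a_n\le\sum_{k+l=n}\;\sum_{|S|=k}\;\sum_{|T|=l}w(S)w(T)\sum_{y\in Y(S,T)}\frac{2L}{1+|y|},
\end{equation}
where $S$ and $T$ range over rooted clusters.

The set $Y(S,T)$ has at most $(2L+1)^dkl$ elements. Let $R=(kl)^{1/d}$. Since $d\ge2$, the points with $|y|\le R$
contribute $O(R^{d-1})$ to the innermost sum in \eqref{e:latrec}. The remaining points contribute $O(kl/R)$. Both are
$O((kl)^{1-1/d})$, with constants depending only on $d$ and $L$. This gives \eqref{e:rec} with $\alpha=1/d$.
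\end{proof}

\end{document}
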